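# Canonical quantization theorems for smooth Poisson manifolds and Lie pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich's formality quasi-isomorphism belongs to a family of such morphisms on which the Grothendieck–Teichmüller group $\mathrm{GRT}_1$ acts. It is a long-standing question whether the quantization of a Poisson manifold changes along this family or, infinitesimally, whether Kontsevich's graph flows can be nontrivial in Poisson cohomology. We prove that these flows are trivial for all $C^\infty$ Poisson structures, with no assumption of analyticity and no restriction on singularities. More generally, $\mathrm{GRT}_1$ acts trivially on the formal deformations attached to any Lie pair. Hence the quantization of Poisson manifolds, Lie algebroids, complex manifolds, foliations and $\mathfrak g$-manifolds does not depend on the associator. The proof constructs a canonical family of trivializations on non-archimedean polydiscs and shows that it varies continuously with the Poisson structure.

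## Introduction

Kontsevich's formality theorem [K2] gives a bijection between gauge classes of formal Poisson structures and gauge classes of star products on a smooth manifold. The $L_\infty$ morphism behind this bijection is not unique. By theorems of Dolgushev [D2] and Willwacher [W], the homotopy classes of formality morphisms given by graph formulas form a torsor under $\mathrm{GRT}_1$, as do Drinfeld associators. The Lie algebra of this group is the degree zero cohomology of Kontsevich's graph complex. A graph cocycle $\gamma$ assigns to each Poisson bivector $\pi$ a Poisson 2-cocycle $\gamma(\pi)$, called its *graph flow* [K1].

Quantization therefore appears to depend on a Poisson structure and on an associator, as Kontsevich pointed out in [K3]. Whether it really does has remained open. Dolgushev–Rogers–Willwacher [DRW] noted that no ordinary Poisson structure with a nontrivial $\mathrm{GRT}_1$-action was known. Kiselev [Ki, §7] asks for such an example, or else for a mechanism that forces triviality. The positive results we know of come from explicit calculation, for instance for the tetrahedral flow in dimension two [Bo] and on Nambu brackets in dimensions three and four [JSK].

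Liao–Stiénon–Xu [LSX] extended the formality theorem to *Lie pairs* $(L,A)$, that is, to inclusions of Lie algebroids over a smooth manifold. They left its consequences for deformation quantization to later work. Their construction applies a formality morphism fiberwise to a Fedosov dg Lie algebroid, so it carries the same ambiguity. Our main result removes it:

*For every Lie pair, every graph flow of every Maurer–Cartan element is a coboundary. Consequently $\mathrm{GRT}_1$ acts trivially on gauge classes of formal deformations.*

See Theorems 2.1 and 2.2. For the pair $(T_M,0)$ this answers the question in its original setting:

*If $\pi$ is a $C^\infty$ Poisson structure on an open subset of $\mathbb R^d$, then $\gamma(\pi)=[\pi,Y]$ for a $C^\infty$ vector field $Y$. All stable formality morphisms quantize $\pi$ to equivalent star products.*

See Theorem 3.1. The statement is special to the degree in which deformations live. In higher degrees the group acts by odd Chern characters, and this action can be nonzero [DRW].

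The flows vanish in Darboux coordinates, so the difficulty lies at the singularities of $\pi$. A smooth Poisson structure may degenerate to infinite order along a complicated closed set. Trivializing its Taylor series at each point is not enough, since these trivializations need not be the Taylor series of one vector field. We proceed in three steps.

1. On a non-archimedean polydisc, Darboux coordinates define a Cousin problem whose solutions trivialize the flow. An estimate in one variable shows that the problem is solvable.
2. The set of solutions varies continuously with $\pi$, even where the rank jumps.
3. Zooming in on a smooth Poisson structure produces a compact family of polydiscs over Robinson's asymptotic fields [R]. A continuous choice of solutions yields approximate smooth trivializations, which converge after correction by coboundaries.

Several ingredients are borrowed. We use formal geometry as in [K2, D1, LSX], Dupont's geodesic simplices [Du], Weinstein's splitting theorem [We], and Polishchuk's condition for lifting a bracket to a blow-up [P]. The last step follows the pattern of Michael's selection theorem [Mi]. The vector field $Y$ that we obtain is not given by a graph formula.

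### Terminology and notations

**Degrees.** A $k$-vector field with coefficients of degree $p$ has total degree $p+k$. Maurer–Cartan (MC) elements have total degree $2$.

**Valued fields.** All valuations are non-archimedean, nontrivial, and trivial on $\mathbb Q$. The valuation ring of $K$ is $K^\circ$. A derivation is *contractive* if $|\partial b|\le|b|$ for all $b$. We write $K\langle x\rangle$ for the Tate algebra, with its Gauss norm. We use its regularity, the Jacobian criterion, Weierstrass division and the Mittag-Leffler decomposition [BGR, FP].

**Ultralimits.** Given valued fields $K_j$ and an ultrafilter on the index set, $\lim K_j$ is the ring of bounded families modulo those tending to $0$. It is a complete valued field, algebraically closed if the $K_j$ are. "Most $j$" means all $j$ in some member of the ultrafilter.

## 1. Preliminaries

### 1.1. Graph cocycles

Let $\mathrm{GC}$ be the complex of connected graphs whose vertices have valence at least three. A cocycle of degree zero is a series $\gamma=\sum_{n\ge4}\gamma_n$, where $\gamma_n$ is a cocycle made of finitely many graphs with $n$ vertices and $2n-2$ edges. One has $H^0(\mathrm{GC})\cong\mathfrak{grt}_1$ [W].

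A graph acts on polyvector fields on a formal affine space. One field is placed at each vertex, and each edge contracts a vector index at one end with a derivative at the other. Cocycles act by $L_\infty$ derivations [K1, W]. Thus, if $\Pi$ is an MC element with coefficients in a cdga, then
$$\gamma_n(\Pi)=\tfrac1{n!}\gamma_n(\Pi,\dots,\Pi)$$
is closed for $d_\Pi=d+[\Pi,-]$. Three facts follow directly from the definition.

* **(G1)** The operators commute with linear changes of coordinates.
* **(G2)** A term vanishes if some vertex carries an affine vector field or a constant bivector. Indeed, such a vertex can have valence at most two.
* **(G3)** If $\Pi$ has no components of polyvector degree above two, then every nonzero term has a bivector on at least $n-2$ vertices. This follows by counting edges.

### 1.2. The action on a Lie pair

Let $(L,A)$ be a real or complex Lie pair over $M$. Following [LSX], consider the Fedosov dgla
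$$\mathfrak T=\operatorname{tot}\big(\Gamma(\wedge^\bullet L^\vee)\otimes\mathscr T^\bullet_{\rm poly}\big)$$
of formal vertical polyvector fields on $L/A$, with differential $[Q,-]$. Let $\mathfrak D$ be its polydifferential analogue. These dglas are quasi-isomorphic to the $L_\infty$ algebras of polyvector fields and polydifferential operators of the pair.

In a local trivialization of $L/A$, write $Q=d_L+\varpi$. Changing the trivialization adds a linear vector field to $\varpi$. By (G1) and (G2), the expression
$$\gamma_Q(\Pi)=\gamma(\varpi+\Pi)$$
is therefore globally defined. It is the flow of an $L_\infty$ derivation $\gamma_Q$ of $\mathfrak T$.

Let $\mathscr U$ be Kontsevich's formality morphism, and let $\Phi:\mathfrak T\to\mathfrak D$ be its fiberwise globalization [LSX]. The same construction applied to $\mathscr U\circ\exp\gamma$ gives $\Phi\circ\exp\gamma_Q$. For manifolds, compare [J].

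Until the end of Section 2.6, $\gamma=\gamma_n$ is homogeneous with rational coefficients.

### 1.3. Frames and lattices

Let $S$ be a commutative $\mathbb Q$-algebra, and let $T$ be a free module of derivations with a commuting basis $\partial_1,\dots,\partial_d$. The jet algebra is $J=\operatorname{Hom}_S(\mathcal U(T),S)$. The basis identifies $J$ with $S[[v]]$, and the Taylor map is
$$t(b)=\sum_\alpha\partial^\alpha b\;v^\alpha/\alpha!,\qquad t(\partial_i)=\partial/\partial v_i .$$
A Poisson bivector $\pi\in\wedge^2T$ gives an $S$-linear Poisson structure $\hat\pi=t(\pi)$ on $J$.

Let $\mathfrak m=(v)$. A *frame* is an $S$-linear section $s:T^\vee=\mathfrak m/\mathfrak m^2\to\mathfrak m$. Equivalently, it is a system of formal coordinates $u$ on $J$, up to linear change. The coordinates $v$ give the *affine frame* of the basis. A frame is *Darboux* if $\hat\pi$ has constant coefficients in it.

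Suppose $S=\mathbf K$ is a field. A *lattice* consists of a subring $\mathcal O$ with fraction field $\mathbf K$ and an $\mathcal O$-module $\mathcal L$ spanned by a commuting basis of $T$ that preserves $\mathcal O$. The subring $J_{\mathcal L}=\mathcal O[[v]]$ is independent of that basis, because it consists of the functionals that are $\mathcal O$-valued on $\mathcal U(\mathcal L)$. We call $s$ *integral* if $s(\mathcal L^\vee)\subset J_{\mathcal L}$, and $\pi$ *integral* if $\pi\in\wedge^2\mathcal L$.

Suppose $\partial_ix=\delta_{i1}$ for some $x\in\mathcal O$. The *logarithmic lattice* along $x$ has basis $x\partial_1,\partial_2,\dots,\partial_d$. The affine frame of $(\partial_i)$ is integral for this lattice as well, since $(t(x)-x)/x=e^{v_1}-1$ in the new jet coordinates.

### 1.4. A cocycle on the space of frames

Two frames $s,s'$ differ by a unique automorphism $g$ of $J$ tangent to the identity. The *geodesic* joining them is $\exp(\tau\log g)\circ s$. A *geodesic simplex* is defined inductively by joining its first vertex to the opposite face. It is a family of frames over a cube, and each of its Taylor coefficients is polynomial in the parameters.

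In the coordinates $u$ of such a family, the de Rham differential of the cube acts on $J$ as $d+A_u$. Here $d$ differentiates coefficients, and $A_u$ is a vector field that vanishes at $u=0$ and has 1-forms as coefficients. The sum $A_u+\hat\pi$ is an MC element. Define
$$\kappa_2(s,s',s'')=\int\gamma(A_u+\hat\pi)\big|_{u=0}\in S,$$
where the function component is integrated over the geodesic triangle.

We also need a version with coefficients. Assume that $T$ kills a subring $S_0$ and that $\partial_i=\partial/\partial\chi_i$ for elements $\chi_i\in S$. Let $C$ be a nonnegatively graded cdga with $C^0=S_0$. Assume that $d_C$ extends to $S$, kills the $\chi_i$, and commutes with the $\partial_i$. Let
$$\Pi=\pi+\vartheta+\varphi\in\mathcal C=C\otimes_{S_0}\wedge^\bullet T$$
be an MC element, split into its bivector, vector and function parts.

Tensor the polyvector fields on $J$ with $C$ and with the forms $d\chi_i$. The result has the differential $D+[t(\Pi),-]$, where
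$$D=d_C+\sum_i d\chi_i\,(\partial_i-\partial/\partial v_i).$$
Define a $C\otimes S$-linear algebra map $r$ from it to $\mathcal C$ by
$$r(v_i)=0,\qquad r(\partial/\partial v_i)=\partial_i,\qquad r(d\chi_i)=d_\Pi\chi_i .$$
Then $r\circ t=\mathrm{id}$, and $r$ is a chain map. It suffices to check this on the generators $S$, $C$, $d\chi_i$, $t(\chi_i)$ and $t(\partial_i)$, where it is immediate.

For a family of frames, write $D$ plus the differential of the cube as $d+A_u$. Then $r\gamma(A_u+t(\Pi))$ is a closed form of total degree two on the cube, with values in $\mathcal C$. Its integrals over points and geodesics give $\kappa_0(s)\in\mathcal C^2$ and $\kappa_1(s,s')\in\mathcal C^1$. Its integral over a triangle is $\kappa_2$.

**Proposition 1.1.** *With suitable orientations, the following hold.*

*(a) We have*
$$\begin{aligned}
d_\Pi\kappa_1(s,s')&=\kappa_0(s')-\kappa_0(s),\\
d_\Pi\kappa_2(s,s',s'')&=\kappa_1(s,s')+\kappa_1(s',s'')-\kappa_1(s,s''),\\
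\kappa_2(s',s'',s''')+\kappa_2(s,s',s''')&=\kappa_2(s,s'',s''')+\kappa_2(s,s',s'').
\end{aligned}$$
*The last identity does not require the coefficient data. The $\kappa_p$ vanish when two consecutive frames coincide.*

*(b) There is an $N$ such that $\kappa_2$ is a universal rational polynomial in the $N$-jets of $\hat\pi$ and of the frames. It has degree $n-2$ in $\hat\pi$. In particular, $\kappa_2\in\mathcal O$ whenever these jets are integral for a lattice.*

*(c) The $\kappa_p$ vanish on Darboux frames. For $N$ large, the polynomial $\kappa_2$ lies in the ideal generated by the* defects*, that is, the nonconstant Taylor coefficients of order at most $N$ of $\hat\pi$ in the three frames.*

*(d) For the affine frame, $\kappa_0=\gamma(\Pi)$.*

*Proof.* Part (a) is Stokes' formula; degenerate faces contribute zero. Part (b) is clear from the definition. By (G1) and (G2), we may compute in any basis of $T^\vee$, in particular in a basis of a given lattice.

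For (c), suppose that $\hat\pi$ is constant modulo an ideal $I$ in two frames. Then $g$ preserves $\hat\pi$ modulo $I$, and so does $\log g$. Hence $\hat\pi$ is constant modulo $I$ on any geodesic simplex with such vertices. By (G2) and (G3), the integrand vanishes modulo $I$. Applying this to the universal polynomial ring gives the second assertion.

In (d), $A_u$ is constant, so $\kappa_0=r\,t(\gamma(\Pi))=\gamma(\Pi)$. ∎

### 1.5. Darboux frames

**Lemma 1.2.** *Let $\mathcal O$ be a local domain containing $\mathbb Q$, with fraction field $\mathbf K$. Let $\hat\pi$ be a Poisson structure on $\mathbf K\otimes\mathcal O[[u]]$. Suppose that the coefficients of each power $\hat\pi^k$ generate $b_k\,\mathcal O[[u]]$ for some $b_k\in\mathbf K$. Then $\hat\pi$ is constant in suitable coordinates of $\mathcal O[[u]]$. Any $u_i$ that are Casimirs can be kept as coordinates.*

*Proof.* Assume $\hat\pi\ne0$ and divide it by $b_1$. Then some coefficient, say $\{u_1,u_2\}$, is a unit. Put $p=u_1$ and solve $\{p,q\}=1$ with $q|_{u_2=0}=0$. The Hamiltonian fields of $p$ and $q$ commute. Extending $u_3,\dots,u_d$ from $p=q=0$ along them gives coordinates $u''$ in which
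$$\hat\pi=\partial_p\wedge\partial_q+\pi''(u'').$$
This is Weinstein's splitting, and it leaves Casimir coordinates unchanged. The coefficients of $(\pi'')^k$ and of $\hat\pi^{k+1}$ generate the same ideal. We conclude by induction. ∎

The lemma gives an integral Darboux frame whenever the coefficients of each $\pi^k$ generate a fractional ideal $(b_k)$ that is zero or has $t(b_k)/b_k$ a unit of $J_{\mathcal L}$. This holds for every $\pi$ if $\mathcal O$ is a valuation ring and the basis of $\mathcal L$ is contractive. It also holds for $\mathcal O=\mathbf K$.

**Lemma 1.3.** *Let $\mathcal O$ be a discrete valuation ring with uniformizer $x$, where $\partial_ix=\delta_{i1}$. Suppose that $\pi$ is integral, has constant rank on $\operatorname{Spec}\mathcal O$, and is tangent to $x=0$. Then some Darboux frame is integral for both the ordinary and the logarithmic lattice.*

*Proof.* Choose integral coordinates $(p,q,c)$ with $\hat\pi=\sum\partial_{p_i}\wedge\partial_{q_i}$. Let $E$ be the Euler field in $(p,q)$. Tangency gives $E\,t(x)=h\,t(x)$ with $h\in(p,q)$. Solving $EH=h$, we obtain
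$$t(x)=e^H(x+c'),$$
where $c'$ depends only on $c$. The linear part of $c'$ is congruent to $dx$ modulo $x$. We may therefore take $c'$ as one of the Casimir coordinates. The element $c'/x=e^{-H}t(x)/x-1$ lies in the logarithmic jet ring. Together with the other coordinates it forms a coordinate system of that ring. ∎

**Lemma 1.4.** *A valued field with commuting contractive derivations has an algebraically closed, spherically complete extension with value group $\mathbb R_{>0}$, to which the derivations extend with the same properties.*

*Proof.* First complete the field. Every finite extension is then tame, hence obtained from unramified and radical steps. Each step has an orthogonal basis of elements $b$ with $|\partial b|\le|b|$. The derivations therefore stay contractive on the algebraic closure. Now take an ultrapower over $\mathbb N$. ∎

## 2. Triviality theorem for Lie pairs

### 2.1. Statements of main theorems

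**Theorem 2.1 (Triviality of graph flows).** *Let $(L,A)$ be a Lie pair over a smooth manifold, and let $\gamma=\gamma_n$ be a graph cocycle of degree zero. For every MC element $\Pi\in\mathfrak T[[\hbar]]$ there is a $Y\in\mathfrak T[[\hbar]]$ such that*
$$\gamma_Q(\Pi)=[Q+\Pi,Y].$$

**Theorem 2.2 (Canonical quantization).** *Let $\gamma$ be any graph cocycle of degree zero. Every MC element $\Pi\in\hbar\mathfrak T[[\hbar]]$ is gauge equivalent to $\exp(\gamma_Q)\Pi$. Hence the bijection*
$$\mathrm{MC}(\hbar\mathfrak T[[\hbar]])/\text{gauge}\longrightarrow\mathrm{MC}(\hbar\mathfrak D[[\hbar]])/\text{gauge}$$
*is the same for all the formality morphisms $\mathscr U\circ\exp\gamma$.*

### 2.2. Primitives

Let $S$ be a regular noetherian domain with fraction field $\mathbf K$, and let $T$ and $\pi$ be as in Section 1.3. Assume that at each prime $P$ of height one, some derivation takes a uniformizer $x$ to a unit. We can then choose a commuting basis over $\mathcal O_P=S_P$ with $\partial_ix=\delta_{i1}$. Tate algebras and their localizations satisfy this assumption.

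If $\pi$ does not have constant rank at $P$, then the coefficients of some $\pi^k$ generate an ideal $(x^e)$ with $e>0$. Every derivation that preserves $\pi$ preserves this ideal, and is therefore tangent to $P$. In particular, $\pi$ is tangent to $P$.

Fix a *reference frame* $s_0$ over $S$. A *primitive* is a $\mathbf K$-valued function $f$ on the Darboux frames over $\mathbf K$ such that
$$f(s')=f(s)-\kappa_2(s,s',s_0).$$
By Proposition 1.1, primitives form a torsor under $\mathbf K$. They extend uniquely to extensions of the differential field $\mathbf K$. For $s$ Darboux and $\sigma$ an arbitrary frame, put
$$f(s,\sigma)=f(s)-\kappa_2(s,\sigma,s_0).$$
The cocycle identity gives
$$f(s',\sigma)-f(s,\sigma)=-\kappa_2(s,s',\sigma),\tag{1}$$
$$f(s,\sigma')-f(s,\sigma)=\kappa_2(s,\sigma,\sigma')-\kappa_2(\sigma,\sigma',s_0).\tag{2}$$

Call $(s,\sigma)$ *admissible at $P$* if $s$ is Darboux, $\sigma$ is integral for the ordinary lattice over $\mathcal O_P$, and one of the following holds:

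1. $\pi$ has constant rank at $P$, and $s$ is integral for the ordinary lattice;
2. $\pi$ is tangent to $P$, and $s$ and $\sigma$ are integral for the logarithmic lattice.

Admissible pairs exist by Lemma 1.2. By (1) and (2), the class of $f(s,\sigma)$ modulo $\mathcal O_P$ is the same for all pairs of one type. When both types occur, Lemma 1.3 provides a pair belonging to both. We say that $f$ is *regular at $P$* if this class is zero, and *regular* if it is regular at every $P$.

A given primitive is regular at all but finitely many $P$, because $\kappa_2$ involves only $N$-jets. Regular primitives, if they exist, form a torsor under $S$.

**Lemma 2.3.** *The following operations preserve regularity.*

*(a) Changing the reference frame to $s_0'$, by $f\mapsto f(-,s_0')$.*

*(b) Replacing $(\pi,f)$ by $(c\pi,c^{n-2}f)$ for a nonzero constant $c$.*

*(c) Extending scalars along an injection $S\to S'$ of such rings, when $T$ extends to a basis of $T'$. Precisely, if $P'\cap S$ is zero, or is a prime of height one at which $f$ is regular, then $f$ is regular at $P'$.*

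*(d) Taking the product with a polydisc carrying a constant Poisson structure and its affine frame.*

*Proof.* Part (a) follows from (2), and (b) from Proposition 1.1(b). In (c), a uniformizer at $P'\cap S\ne0$ has a unit derivative, so it remains a uniformizer at $P'$. Admissible pairs therefore remain admissible. If $P'\cap S=0$, then everything defined over $\mathbf K$ is integral at $P'$. In (d), products of admissible pairs are admissible, and $\kappa_2$ is unchanged by (G2). ∎

We next show that regular primitives trivialize the flow. Let
$$S=K\langle m,\chi\rangle,\qquad S_0=K\langle m\rangle,$$
with $K$ complete and algebraically closed. Let $\Pi=\pi+\vartheta+\varphi$ be an MC element built from the *vertical* derivations $\partial/\partial\chi_i$, as in Section 1.4. Primitives of $\pi$ are defined using *all* coordinate derivations of $S$.

Call a frame *adapted* if each $s(dm_a)$ is a power series in the elements $t(m_b)-m_b$ alone. Setting these elements to zero turns an adapted frame into a vertical frame. This operation respects geodesic simplices.

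It also preserves $\kappa_2$. To see this, note that each term of $\kappa_2$ has exactly two vertices carrying $A_u$, and only these can emit an edge in an $m$-direction. Such a component of $A_u$ depends only on the base coordinates. Its vertex would then need two incoming edges in $m$-directions, and only one is available.

Assume that $s_0$ is adapted and induces the vertical affine frame. Adapted Darboux frames $s$ exist by Lemma 1.2. Using the vertical $\kappa_1$, put
$$Y(f)=\kappa_1(s,s_0)+d_\Pi f(s).$$

**Proposition 2.4.** *The element $Y(f)$ is independent of $s$, and*
$$d_\Pi Y(f)=\gamma(\Pi),\qquad Y(f+h)=Y(f)+d_\Pi h .$$
*If $f$ is regular at $P$, then $Y(f)$ has no pole along $P$. The same holds over a localization of a Tate algebra when there are no variables $m$.*

*Proof.* Proposition 1.1 gives the first assertions. It also gives, for every adapted $\sigma$,
$$Y(f)=\kappa_1(s,\sigma)+\kappa_1(\sigma,s_0)+d_\Pi f(s,\sigma).\tag{3}$$

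Consider the integrality of $\kappa_1$. After $r$ is applied to the forms $d\chi_i$, the vector field part of $A_u+t(\Pi)$ is $\sum\nabla(u_i)\,\partial/\partial u_i$. Here $\nabla$ is the differential of the cube plus the derivation
$$b\mapsto d_\Pi b,\qquad t(b)\mapsto t(d_Cb+\vartheta b)\qquad(b\in S).$$
The ordinary vertical jet ring is generated by elements $t(z)-z$, so it is stable under $\nabla$. The logarithmic one has the further generator $t(x)/x-1$. It is stable provided that $\pi$ and $d_C+\vartheta$ are tangent to $P$. In either case, $\kappa_1$ of two integral frames has no pole.

It remains to choose an adapted admissible pair in (3). There are three cases.

*The rank of $\pi$ is constant at $P$.* Use the ordinary lattice and $\sigma=s_0$.

*The rank is not constant, and some vertical derivation is transverse to $P$.* Take $x$ as a vertical coordinate, and let $\sigma$ be the affine frame of the new coordinates. The MC equation says that $d_C+\vartheta$ preserves $\pi$, so it is tangent to $P$. Use the logarithmic lattice.

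*All vertical derivations are tangent to $P$.* On each fiber, a generator of $P$ then divides its own derivatives, so it is either zero or nowhere zero. Thus $P$ is generated by some $x\in S_0$. Take $x$ as a base coordinate and use the logarithmic lattice. The induced vertical frames are integral for the ordinary vertical lattice. ∎

### 2.3. An estimate in one variable

Let $F$ be a field as in Lemma 1.4, with derivations $\partial_2,\dots,\partial_d$. Put $S=F\langle y\rangle$, with $\partial_1=\partial/\partial y$ and $\partial_iy=0$ for $i>1$.

Write $\xi=(a,\rho)$ for the closed disc $|y-a|\le\rho$. Its Gauss norm is $|\cdot|_\xi$, with valuation ring $\mathcal O_\xi$. The unit disc is $\eta$. The *residue discs* of $\xi$ are its open subdiscs of radius $\rho$. If $D$ is $\xi$ or a residue disc of $\xi$, let $\operatorname{pp}_Du$ be the sum of the principal parts of $u\in\mathbf K$ at its poles in $D$. The Mittag-Leffler decomposition gives
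$$|\operatorname{pp}_Du|_\eta\le\rho\,|\operatorname{pp}_Du|_\xi\le\rho\,|u|_\xi .\tag{4}$$

For $i>1$, put $\partial_i^a=\partial_i+\partial_i(a)\,\partial_1$. Let $\sigma_a$ be the affine frame of $(\partial_1,\partial_2^a,\dots,\partial_d^a)$. The derivations
$$(y-a)\partial_1,\ \partial_2^a,\ \dots,\ \partial_d^a$$
commute and are contractive for every norm $|\cdot|_{(a,\rho)}$. They span a lattice $\mathcal L_\xi$ over $\mathcal O_\xi$. This lattice does not depend on the center, because $|\partial_i(a-a')|\le|a-a'|$. The frame $\sigma_a$ is integral over $F^\circ\langle y\rangle$, for $\mathcal L_\xi$, and for the logarithmic lattice at $a$. Call a frame *$\xi$-integral* if its $N$-jet is integral for $\mathcal L_\xi$.

We will use the following local constancy.

**(LC)** *Fix $a$, a radius $\rho_0\ge0$, and a side of $\rho_0$. Some Darboux frame is $(a,\rho)$-integral for all positive $\rho$ close to $\rho_0$ on that side, including $\rho_0$ itself if it is positive. If $\rho_0=0$, this frame is also integral for the logarithmic lattice at $a$.*

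Indeed, the functions of norm at most $1$ for all $\rho$ sufficiently close to $\rho_0$ on that side form a valuation ring. Lemma 1.2 applies to it, and an $N$-jet has finitely many coefficients.

Now let $\mathscr D$ be a set of closed discs that contains every intersection of positive radius of a chain in $\mathscr D$. Suppose that functions $u(s,a)\in\mathbf K$ are given, for Darboux frames $s$ and points $a$. Attach to $\xi\in\mathscr D$ those $u(s,a)$ for which $a\in\xi$ and $s$ is $\xi$-integral. Suppose that any two of them differ by at most $\theta$ in the norm $|\cdot|_\xi$.

Call $D$, equal to $\xi$ or to a residue disc of $\xi$, *heavy* if $|\operatorname{pp}_Du|_\eta>\theta$ for the functions $u$ attached to $\xi$. By (4), this does not depend on the choice of $u$.

**Lemma 2.5.** *Every heavy disc of $\mathscr D$ contains one of the following:*

*(i) a heavy disc $(a,\rho_0)\in\mathscr D$ whose residue disc at $a$ is heavy, such that $(a,\rho)\notin\mathscr D$ for values $\rho<\rho_0$ arbitrarily close to $\rho_0$;*

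*(ii) a chain of heavy discs of $\mathscr D$ shrinking to a point.*

*Proof.* Take a maximal chain of heavy discs of $\mathscr D$ inside the given one. By spherical completeness, they have a common center. If their radii tend to zero, we have (ii).

Otherwise their intersection $\xi$ lies in $\mathscr D$. By (LC), one function $u$ is attached both to $\xi$ and to slightly larger discs of the chain. Since $u$ has finitely many poles, its principal parts on these discs agree. Hence $\xi$ is heavy, and by the ultrametric inequality so is one of its residue discs. If (i) failed, the same use of (LC) on the inner side would give a smaller heavy disc of $\mathscr D$. This contradicts maximality. ∎

**Proposition 2.6.** *Suppose that $\pi$ and $s_0$ are integral over $F^\circ\langle y\rangle$. For every regular primitive $f$ and every $\eta$-integral Darboux frame $s$,*
$$|\operatorname{pp}_\eta f(s)|_\eta\le1 .$$

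*Proof.* Let $\mathscr D$ consist of the discs $\xi$ for which $\pi$ is $\mathcal L_\xi$-integral, and put $u(s,a)=f(s,\sigma_a)$. By (1) and (2), we may take $\theta=1$. We must show that $\eta$ is not heavy. It suffices to exclude both cases of Lemma 2.5.

In case (ii), integrality on arbitrarily small discs about the limit point $a$ forces $\pi$ to be tangent to $y=a$. Take the frame $s$ given by (LC) with $\rho_0=0$. The pair $(s,\sigma_a)$ is admissible at $a$, so $u(s,a)$ has no pole near $a$. Small discs about $a$ are therefore not heavy.

In case (i), replace $y$ by $(y-a)/c$, where $|c|=\rho_0$, and adjust $\partial_2,\dots,\partial_d$ so that they kill the new variable. The residue disc becomes the open unit disc $D$. If all the coefficients $\pi^{1i}$ had $|\pi^{1i}(0)|<1$, then $\pi$ would be integral on all slightly smaller discs. So some $\pi^{1i}$ is a unit on $D$. The $i$th column of $\pi$ is then an integral Poisson vector field $\zeta$ with $\zeta(y)$ a unit on $D$.

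Suppose $\pi^k\ne0$. Divide its coefficients by an element $b_k\in F$ so that their largest Gauss norm is $1$. The ideal that they generate is stable under $\zeta$, and so is its reduction in the polynomial ring over the residue field. In that ring, $\zeta$ lowers every positive order of vanishing at $y=0$ by one. Hence one of the normalized coefficients is a unit on $D$.

Lemma 1.2 now applies to the local ring of elements of $\mathbf K$ that are holomorphic and bounded by $1$ on $D$. It gives a Darboux frame $s$ for which $(s,\sigma_a)$ is admissible at every point of $D$. Thus $u(s,a)$ has no poles in $D$, and $D$ is not heavy. ∎

### 2.4. Primitives on a polydisc

Let $K$ be complete and algebraically closed, and put $S=K\langle x_1,\dots,x_d\rangle$. Apply Lemma 1.4 to the fraction field of $K\langle x_2,\dots,x_d\rangle$. This gives an isometric *slice* $S\subset F\langle x_1\rangle$, on which regular primitives stay regular by Lemma 2.3(c).

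Given $u\in\mathbf K$, a generic rational linear change of coordinates makes its denominator distinguished in $x_1$. Weierstrass division then gives
$$u-\operatorname{pp}_\eta u\in S.\tag{5}$$

**Proposition 2.7.** *Every Poisson structure on $S$ has a regular primitive. If $\pi$ and $s_0$ are integral over $K^\circ\langle x\rangle$, then some regular primitive satisfies $|f(s)|\le1$ for all Darboux frames $s$ that are integral for the Gauss norm.*

*Proof.* The second assertion follows from the first by (5) and Proposition 2.6. We prove the first.

*Reduction to dimension two.* Take any primitive $f$, and let $b_P\in\mathbf K/\mathcal O_P$ be the class for which $f-b_P$ is regular at $P$. We need one $b\in\mathbf K$ representing all the $b_P$. Choose a nonzero $\Delta\in S$ that kills them all. The classes $\Delta b_P$ define an element of the total ring of fractions of $S/\Delta$, and $b$ exists exactly when this element lies in $S/\Delta$. Since $S/\Delta$ is Cohen–Macaulay, it suffices to solve the problem over $\mathcal O=S_{\mathfrak p}$ for each prime $\mathfrak p$ of height two.

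The obstruction is a class
$$c\in\operatorname{coker}\Big(\mathbf K\to\bigoplus_{P\subset\mathfrak p}\mathbf K/\mathcal O_P\Big),$$
and it is killed by a power of $\mathfrak p$. Suppose $c\neq0$.

*Invariance of $\mathfrak p$.* Let $\zeta$ be a Poisson vector field over $\mathcal O$. Apply Proposition 2.4 to $\Pi=\pi+\epsilon\zeta$, where $\epsilon$ has degree one. The $\epsilon$-component of $Y(f)$ represents every $\zeta(b_P)$, up to a common sign. Hence $\zeta c=0$.

It follows that $\zeta$ preserves $\mathfrak p$. Otherwise $\zeta(x)$ is a unit for some $x\in\mathfrak p$. Applying $\zeta$ to $x^kc=0$, with $k$ minimal, then gives $x^{k-1}c=0$, a contradiction.

Choose coordinates $(x,y,z)$ on $\mathcal O$ with $\mathfrak p=(x,y)$. Taking Hamiltonian fields for $\zeta$ shows that all brackets with $x$ and with $y$ lie in $\mathfrak p$. Taking the modular field $\sum_{i,j}\partial_i(\pi^{ij})\partial_j$ then shows that $\{x,y\}\in\mathfrak p^2$. Therefore $\pi$ is integral for the commuting basis
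$$x\partial_x+y\partial_y,\qquad x\partial_y,\qquad\partial_z,\tag{6}$$
over $\mathcal O[y/x]$. The affine frame of $(x,y,z)$ is integral for it too, and we use it as the reference frame.

*Vanishing of the obstruction.* The basis (6) is contractive for the $\mathfrak p$-adic valuation. Choose a Darboux frame $s$ integral for this valuation, and normalize $f$ by $f(s)=0$.

Write $\hat{\mathcal O}=k[[x,y]]$, where $k$ is the common kernel of $\partial_x$ and $\partial_y$. After a rational linear change of $(x,y)$, we may replace $\Delta$ by a Weierstrass polynomial in $y$ whose degree $e$ equals its order at $\mathfrak p$. The classes $b_P$ are then represented by
$$G=h/\Delta,\qquad h\in k((x))[y],\quad\deg_yh<e .$$
By faithful flatness, $c=0$ if $h\in k[[x]][y]$.

Apply Lemma 1.4 to $k((x))$ with the derivations $x\partial_x$ and $\partial_z$, and embed $\mathcal O$ in $F\langle y/x\rangle$. This disc contains all the roots of $\Delta$, and $f-G$ is regular on it. Proposition 2.6 gives $|G|_\eta\le1$. Writing $h=\sum h_i(x)y^i$, we obtain $\operatorname{ord}h_i\ge e-i>0$. Thus $c=0$, a contradiction. ∎

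### 2.5. Continuity of primitives

Let $K_j$ be complete algebraically closed valued fields, and put $K=\lim K_j$. Give the fraction field $\mathbf K_j$ of $K_j\langle x\rangle$ its Gauss norm. The differential field $\mathbf K^*=\lim\mathbf K_j$ contains $K\langle x\rangle$ isometrically.

Suppose that Poisson structures $\pi_j$ and reference frames over $K_j\langle x\rangle$ converge in $\mathbf K^*$ to a Poisson structure $\pi$ and a reference frame over $K\langle x\rangle$. Choose Darboux frames $s_j$ for $\pi_j$ with each Taylor coefficient bounded in $j$. Then $s^*=\lim s_j$ is a Darboux frame for $\pi$ over $\mathbf K^*$.

If $f_j$ are primitives and the $f_j(s_j)$ are bounded, define a primitive $\lim f_j$ over $\mathbf K^*$ by
$$(\lim f_j)(s^*)=\lim f_j(s_j).$$
By Proposition 1.1(b), this is independent of the $s_j$ and compatible with changes of reference frame.

**Lemma 2.8.** *Suppose that the limit $\pi$ is constant. On polydiscs of any fixed radius $\rho<1$, every regular primitive of $\pi$ is a limit of regular primitives of the $\pi_j$.*

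*Proof.* Scale the bivectors so that they are integral. Over $K_j^\circ[[x]]$, perform the splitting step of Lemma 1.2 as many times as it is performed for $\pi$. For most $j$ the same pivots can be used. We obtain coordinates $(x',x'')$ in which
$$\pi_j=\pi_j'+\pi_j''(x''),$$
with $\pi'_j$ constant. Here $|\pi_j''|\to0$. Indeed, the splitting commutes with reduction modulo small ideals, and it leaves no remainder for $\pi$.

The coordinate changes preserve the polydisc of radius $\rho$ and converge on it. Use their affine frames $\sigma_j$ as reference frames. Apply Proposition 2.7 to a constant multiple of $\pi_j''$, and then Lemma 2.3(b) and (d). This gives regular primitives with $f_j(s_j)\to0$.

The frame $\sigma=\lim\sigma_j$ is a Darboux frame defined over the whole polydisc, and $(\lim f_j)(\sigma)=0$. So this limit is a regular primitive. All the others differ from it by elements of the Tate algebra, and such elements are limits. ∎

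**Proposition 2.9.** *For arbitrary $\pi$, every regular primitive $f$ of $\pi$ over $K\langle x\rangle$ is a limit of regular primitives of the $\pi_j$.*

*Proof.* By Lemma 2.3, we may assume that the reference frames are affine and that $|\pi_j|\le\frac12$.

*Setup.* Fix a Darboux frame $\sigma$ for $\pi$ over $\mathbf K$. Write $f(\sigma)$ and the coefficients of the $N$-jet of $\sigma$ as quotients of elements of $K\langle x\rangle$, and choose representatives of these elements. This gives functions $g_j\to f(\sigma)$ and frames $\sigma_j$. Put
$$\tilde f_j(s)=g_j+\kappa_2(s,\sigma_j,s_0).\tag{7}$$
Then $\lim\tilde f_j(s_j)=f(s^*)$.

Take arbitrary regular primitives $f_j$, and set $u_j(s)=f_j(s)-\tilde f_j(s)$. By (1),
$$u_j(s')-u_j(s)=-\kappa_2(s,s',\sigma_j).\tag{8}$$

Take $s_j$ integral for the Gauss norm. For each $j$, choose a slice $F_j\langle y\rangle$ for which (5) applies to $u_j(s_j)$. It suffices to prove that
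$$|\operatorname{pp}_\eta u_j(s_j)|_\eta\to0,$$
since we can then subtract the holomorphic part of $u_j(s_j)$ from $f_j$. Suppose instead that these norms exceed some $\theta>0$ for most $j$. Put $F=\lim F_j$. The data $\pi$ and $f$ extend to $F\langle y\rangle$.

*Locating the failure.* Fix $\rho>0$. On all discs $\xi$ of radius at least $\rho$, the $N$-jets of $\sigma_j$ and of $\xi$-integral frames are uniformly bounded. The defects of $\sigma_j$ tend to zero uniformly there. By (8) and Proposition 1.1(c), Lemma 2.5 applies for most $j$ to this set of discs and the functions $u_j(s)$. It shows that every heavy disc of radius at least $\rho$ contains a heavy disc of radius exactly $\rho$.

For each $l$ and most $j$, we thus obtain nested heavy discs of radii $2^{-1},\dots,2^{-l}$. For each $j$, fix such a chain of greatest length, possibly infinite. The limits of the centers form a Cauchy sequence in $F$. Write its limit as $a=\lim a_j$. For every $\rho=2^{-l}$, the disc $\xi_j=(a_j,\rho)$ is then heavy for most $j$.

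We show that this fails for small $\rho$. From now on, $s_j$ is a Darboux frame integral for $\mathcal L_{\xi_j}$, and limits are taken in the norms $|\cdot|_{\xi_j}$. The formula $\lim\tilde f_j(s_j)=f(s^*)$ still holds.

*Case 1: $\pi$ is tangent to $y=a$.* The norm of $\pi$ in the lattice $\mathcal L_{(a,\rho)}$ is at most $\frac12$. So $\pi_j$ is integral on $\xi_j$ for most $j$. Apply Proposition 2.6 to this disc, with reference frame $\sigma_{a_j}$. It gives
$$|\operatorname{pp}_{\xi_j}f_j(s_j,\sigma_{a_j})|_{\xi_j}\le1 .$$
On the other hand,
$$\lim\big(f_j(s_j,\sigma_{a_j})-u_j(s_j)\big)=f(s^*,\sigma_a)=f(s_a,\sigma_a)-\kappa_2(s_a,s^*,\sigma_a),$$
where $s_a$ is the frame given by (LC) at $a$ with $\rho_0=0$.

The function $f(s_a,\sigma_a)$ has no pole at $a$, because $f$ is regular. For small $\rho$, the last term has norm at most $1$. Hence (4) gives
$$|\operatorname{pp}_{\xi_j}u_j(s_j)|_\eta\le c_1\rho$$
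for most $j$, with $c_1$ independent of $\rho$. This is less than $\theta$ when $\rho$ is small.

*Case 2: $\pi$ is not tangent to $y=a$.* Then $\pi$ has constant rank at $a$. Define
$$\iota_j:F_j\langle y\rangle\to F_j\langle w_1/\rho,\dots,w_d/\rho\rangle$$
by taking the Taylor series for the basis $(\partial_1,\partial_2^{a_j},\dots,\partial_d^{a_j})$ and evaluating its coefficients at $y=a_j$. In the target, $F_j$ is treated as a field of constants. The map $\iota_j$ is a differential homomorphism, isometric for $|\cdot|_{\xi_j}$. Restriction to the $w_1$-axis recovers the original function on $\xi_j$. Define $\iota$ similarly at $a$.

By Lemma 1.2, $\iota\pi$ is constant in suitable coordinates on a small polydisc. Take $\rho$ smaller than its radius, and choose representatives of these coordinates. Lemma 2.8 gives regular primitives $f_j'$ of $\iota_j\pi_j$ on the polydisc of radius $\rho$ with $\lim f_j'=\iota f$.

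The difference $H_j=\iota_jf_j-f_j'$ is holomorphic on this polydisc, and
$$\iota_ju_j(s_j)-H_j=f_j'(\iota_js_j)-\iota_j\tilde f_j(s_j)\longrightarrow0 .$$
Clear denominators and restrict to the $w_1$-axis. We find that $u_j(s_j)$ is within $o(1)$, in the norm $|\cdot|_{\xi_j}$, of a function holomorphic on $\xi_j$. By (4), $\xi_j$ is not heavy.

Both cases contradict the choice of $a$. ∎

### 2.6. Proof of Theorem 2.1

By linearity, we may assume that $\gamma$ is rational. We work with complex coefficients and take real parts at the end if the pair is real.

Locally, the coefficients of $\Pi$ are smooth functions of $m\in M$ and formal series in $\hbar$ and the fiber coordinates $\chi$ of $L/A$. We regard $(m,\hbar)$ as base variables and put $C=\Gamma(\wedge^\bullet L^\vee)[[\hbar]]$. In a trivialization, the preceding sections will be applied to the MC element $\varpi+\Pi$. Write $\delta=[Q+\Pi,-]$. Using a partition of unity, fix a smooth adapted reference frame that induces the affine frame on the fibers.

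**Asymptotic fields.** Choose a locally finite family of relatively compact trivializing charts, with a subordinate partition of unity. Multiply it by the standard partitions of unity for the grids of mesh $\varepsilon=2^{-k}$ in these charts. At each level $k$ we obtain a partition of unity $\{\psi_i\}$. The function $\psi_i$ is supported within $O(\varepsilon)$ of a point $p_i$, its $l$th derivatives are $O(\varepsilon^{-l})$, and the supports have bounded overlap. All estimates are understood locally uniformly on $M$.

Let $I$ be the set of indices belonging to one chart, over all large levels. Write $k_i$ for the level of $i$. Let $\mathbf A$ be the ring of complex families $(a_i)_{i\in I}$ with
$$\|a\|=\limsup|a_i|^{1/k_i}<\infty,$$
modulo those with $\|a\|=0$. This is a complete non-archimedean normed ring.

Let $\Omega$ be the compact, totally disconnected space of nonprincipal ultrafilters on $I$. Each $\omega\in\Omega$ defines a multiplicative seminorm
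$$|a|_\omega=\lim_\omega|a_i|^{1/k_i}.$$
It depends continuously on $\omega$, and $\|a\|=\max_\omega|a|_\omega$. The quotient of $\mathbf A$ by its kernel is Robinson's field $K_\omega$, which is complete and algebraically closed, with residue characteristic zero [R]. Elements of $K_\omega\langle x\rangle$ lift to $\mathbf A\langle x\rangle$.

Substitute
$$m=p_i+\varepsilon m',\qquad\hbar=\varepsilon\hbar',\qquad\chi=\varepsilon\chi',$$
and put $x=(m',\hbar',\chi')$. Taylor expansion takes smooth coefficients to $\mathbf A\langle x\rangle$, because $\|\varepsilon\|=\frac12$. It preserves all differential identities. For each $\omega$ we therefore have an exact Poisson structure over $K_\omega\langle x\rangle$. Its set $\mathcal P_\omega$ of regular primitives is nonempty by Proposition 2.7. It is complete for the metric $|f-f'|$.

**A continuous family of primitives.** If an ultrafilter on $\Omega$ converges to $\omega_0$, then $K_{\omega_0}$ embeds isometrically in $\lim K_\omega$. Define the *oscillation* of a family $f_\omega\in\mathcal P_\omega$ at $\omega_0$ as the supremum of
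$$|\lim f_\omega-f_{\omega_0}|$$
over all such ultrafilters. It is infinite if some limit does not exist.

We claim that, given $f\in\mathcal P_{\omega_0}$ and $\theta>0$, there is a family through $f$ on a clopen neighborhood of $\omega_0$ whose oscillation is at most $\theta$ at every point.

To prove this, lift the data in (7) to quotients of elements of $\mathbf A\langle x\rangle$. We obtain $\sigma_\omega$ and $\tilde f_\omega$ for $\omega$ near $\omega_0$. By Proposition 2.9, on a smaller neighborhood we can choose $f_\omega\in\mathcal P_\omega$, with $f_{\omega_0}=f$, such that
$$|f_\omega(s_\omega)-\tilde f_\omega(s_\omega)|\le\theta$$
for integral Darboux frames $s_\omega$. The defects of $\sigma_\omega$ tend to zero at $\omega_0$. Shrink the neighborhood until the right side of (8) has norm at most $\theta$ for all integral Darboux frames, over any isometric extension field. This is possible by Proposition 1.1(c).

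At any point $\omega_1$ of this neighborhood, both $\lim f_\omega$ and $f_{\omega_1}$ are then within $\theta$ of $\tilde f_{\omega_1}$ when evaluated at $\lim s_\omega$. This proves the claim.

Patching over a finite clopen partition gives a global family of oscillation at most $1$. Suppose that a global family has oscillation at most $\theta$. Apply the claim, with $\theta/2$, through each of its values. After shrinking the neighborhoods, the new local families stay within $2\theta$ of the old one. Patch them and repeat. The resulting families converge uniformly to a family $(f_\omega)$ of oscillation zero.

**Return to smooth functions.** Suppose a family $h_\omega\in K_\omega\langle x\rangle$ satisfies $\lim h_\omega=h_{\omega_0}$ for every convergent ultrafilter. Then it is locally uniformly approximated by lifts of its values. By clopen patching and completeness, it comes from an element of $\mathbf A\langle x\rangle$. The formula defining $Y(f)$ commutes with limits, so this applies to the coefficients of $Y(f_\omega)$.

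An element of $\mathbf A\langle x\rangle$ gives a family of smooth objects on the supports of the $\psi_i$. To obtain it, choose representatives of the coefficients and truncate at a degree that tends slowly enough to infinity. Every derivative of every coefficient in $(\hbar,\chi)$ then has polynomial growth in $\varepsilon^{-1}$.

Write $\approx$ for equality up to terms for which all these derivatives are $O(\varepsilon^l)$ for every $l$. Modulo $\approx$, the construction is well defined and respects products and derivatives. By Taylor's formula, it recovers a smooth function from its Taylor series. Proposition 2.4 therefore gives local elements $Y_i$ with
$$\delta Y_i\approx\gamma_Q(\Pi).$$

Now consider pairs $(i,j)$ whose supports meet and whose levels differ by at most one. Repeat the construction of $\mathbf A$ with such pairs as indices. The two rescaled coordinate systems differ by an isometric automorphism of the Tate algebra, and the two Taylor expansions agree under it. By Lemma 2.3(c), the chosen families pull back to two families of regular primitives, both of oscillation zero.

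Their difference gives smooth functions $h_{ij}$ such that, on common supports,
$$Y_i-Y_j\approx\delta h_{ij},\qquad h_{ij}+h_{jl}\approx h_{il}.$$
These relations hold because the corresponding exact identities hold at every ultrafilter on the set of pairs or triples.

**Convergence.** At level $k$, put
$$b_i=\sum_l\psi_lh_{li},\qquad Y^{(k)}=\sum_i\psi_i\,(Y_i+\delta b_i),$$
with all indices of level $k$. The cocycle relation gives $Y_i+\delta b_i\approx Y_j+\delta b_j$ on overlaps. Hence $Y^{(k)}\approx Y_i+\delta b_i$ on the support of $\psi_i$, and
$$\delta Y^{(k)}\approx\gamma_Q(\Pi).$$

Put $H^{(k)}=\sum\psi_i\psi_jh_{ij}$, with $i$ of level $k+1$ and $j$ of level $k$. The same relation gives $H^{(k)}\approx h_{ij}+b_i-b_j$ on overlaps, so
$$Y^{(k+1)}-Y^{(k)}\approx\delta H^{(k)}.$$
On each compact set, the definitions above make sense for all large $k$. Extend the finitely many missing terms there by cutoffs. The sequence
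$$Y^{(k)}-\delta\sum_{l<k}H^{(l)}$$
then has successive differences $\approx0$. It converges coefficientwise in the $C^\infty$ topology. Since $\delta^2=0$, its limit $Y$ satisfies $\delta Y=\gamma_Q(\Pi)$. ∎

### 2.7. Proof of Theorem 2.2

Let $\lambda$ multiply $k$-vector fields by $\hbar^{k-1}$. This is an automorphism of the dgla $\mathfrak T((\hbar))$. We can write $\Pi=\lambda\Pi'$, where $\Pi'$ is an MC element of $\mathfrak T[[\hbar]]$. Counting edges gives
$$(\gamma_n)_Q(\Pi)=\hbar^{n-1}\lambda\big((\gamma_n)_Q(\Pi')\big).$$
By Theorem 2.1, the left side is the coboundary of an element of $\hbar^{n-2}\mathfrak T[[\hbar]]$. Summing over $n$, we obtain
$$\gamma_Q(\Pi)=[Q+\Pi,Y_0],\qquad Y_0\in\hbar\mathfrak T[[\hbar]].$$

Put $\Pi_\tau=\exp(\tau\gamma_Q)\Pi$. By (G3), this is polynomial in $\tau$ modulo each power of $\hbar$. The tangent map of $\exp(\tau\gamma_Q)$ at $\Pi$ is a chain map between the twisted complexes, and it takes $\dot\Pi_0$ to $\dot\Pi_\tau$. Let $Y_\tau$ be the image of $Y_0$ under this map. Then
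$$\dot\Pi_\tau=[Q+\Pi_\tau,Y_\tau].$$
This equation integrates to a gauge equivalence between $\Pi_0$ and $\Pi_1$. The last assertion follows from Section 1.2. ∎

## 3. Applications

### 3.1. Poisson manifolds

A *stable formality morphism* is one given by graph formulas independent of the dimension, in the sense of [D2]. The main theorem of [D2], combined with [W], says that any two of them differ, up to homotopy, by $\exp\gamma$ for a degree zero cocycle $\gamma\in\mathrm{GC}$.

**Theorem 3.1 (Canonical quantization of smooth Poisson structures).** *Let $U\subset\mathbb R^d$ be open.*

1. *For every $C^\infty$ Poisson structure $\pi$ on $U$ and every graph cocycle $\gamma_n$ of degree zero, $\gamma_n(\pi)=[\pi,Y]$ for some $C^\infty$ vector field $Y$ on $U$.*
2. *All stable formality morphisms induce the same bijection between gauge classes of smooth formal Poisson structures and gauge classes of star products on $U$.*

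*On an arbitrary smooth manifold, the globalizations of all the morphisms $\mathscr U\circ\exp\gamma$ induce the same bijection.*

*Proof.* Use the Lie pair $(T_U,0)$ with the flat connection. The Taylor map $t$ is a quasi-isomorphism of dglas onto the Fedosov resolution [D1], and $\varpi$ is constant. Hence $\gamma_Q(t\pi)=t\gamma(\pi)$ by (G2).

Apply Theorem 2.1 to $t\pi$ and set $\hbar=0$. Applying the chain map $r$ of Section 1.4 gives (1). Theorem 2.2 shows that $\exp\gamma$ fixes every gauge class. Homotopic $L_\infty$ morphisms induce the same map on gauge classes, so (2) follows from the theorem of Dolgushev quoted above. The last assertion is Theorem 2.2 for $(T_M,0)$. ∎

Stable formality morphisms with rational weights exist [D3]. Thus Kontsevich's star product for any smooth Poisson structure on $U$ is equivalent to one given by a graph formula with rational weights.

### 3.2. Complex manifolds

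For the pair $(T_X\otimes\mathbb C,T_X^{0,1})$, the dgla $\mathfrak T$ is quasi-isomorphic to the Dolbeault dgla of polyvector fields. Its formal MC elements combine a bivector, a deformation of the complex structure, and a gerbe component. Theorem 2.2 gives the following.

**Corollary 3.2.** *For every complex manifold $X$, the group $\mathrm{GRT}_1$ acts trivially on the gauge classes of formal MC elements of $\Omega^{0,\bullet}(X,\wedge^\bullet T_X^{1,0})$.*

In contrast, the same group acts nontrivially on the full cohomology $H^\bullet(X,\wedge^\bullet T_X)$ of suitable Calabi–Yau varieties [DRW]. Thus the Kontsevich–Duflo isomorphism can depend on the formality morphism, although the correspondence between formal deformations does not.

### 3.3. Lie algebroids, foliations and $\mathfrak g$-manifolds

Apply Theorem 2.2 to the pairs $(L,0)$, $(T_M,T_{\mathcal F})$ and $((\mathfrak g\ltimes M)\bowtie T_M,\ \mathfrak g\ltimes M)$.

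**Corollary 3.3.** *Up to gauge equivalence, the following quantizations are the same for all the morphisms $\mathscr U\circ\exp\gamma$:*

1. *the formal twist of $\mathcal U(L)$ quantizing a Poisson element of $\Gamma(\wedge^2L)$, for any smooth Lie algebroid $L$;*
2. *the quantization of a transverse Poisson structure on a regular foliation;*
3. *the quantization of an invariant Poisson structure on a $\mathfrak g$-manifold.*

In (2) and (3), a quantization means an MC element of the full polydifferential complex of the pair, as furnished by [LSX]. It includes the leafwise or equivariant homotopies.
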